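# Sharp bounds in the Freiman–Ruzsa theorem via sums of dilates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an inverse theorem for sums of dilates in an arbitrary abelian group, with absolute constants. If $|A+a\cdot A|\le K|A|$ for all $1\le a\le L$, where $L\ge\log K$, then $A$ is covered by $K^{O(1)}$ translates of a coset progression of rank $O(\log K/\log L)$ and size at most $K^{O(1)}|A|$. This gives Marton's conjecture in groups of exponent $m$ with the optimal bound $(2K)^{O(\log m)}$, in place of $(2K)^{O(m^3)}$. A version for small $L$ gives Freiman's theorem with the optimal rank $O(\log K)$, and with covering and size bounds that match the Lovett–Regev lower bound. We also obtain the optimal bound $e^{O(K)}$ in the containment form of Freiman's theorem.

## 1. Introduction

Throughout, $A$ is a finite non-empty subset of an abelian group $G$, and $a\cdot A=\{ax:x\in A\}$. Logarithms are natural and implied constants are absolute. A *coset progression of rank $k$* is a set
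$$P=x_0+H+\{n_1x_1+\dots+n_kx_k:0\le n_i<N_i\},$$
where $H$ is a finite subgroup. Its *volume* is $|H|\prod N_i$, and it is *proper* if its size equals its volume.

Madiman, Marcus and Tetali [9], alongside Ruzsa and Tao [14], set out to build a sumset calculus based on entropy. The central problem for such a calculus is to describe the sets with $|A+A|\le K|A|$ as efficiently as possible. By the theorems of Freiman and of Green and Ruzsa [6], these sets are controlled by coset progressions.

### Previous results

* If $mG=0$, Gowers, Green, Manners and Tao [4, 5] proved Marton's conjecture: $A$ is covered by $(2K)^{O(m^3)}$ cosets of a subgroup of size at most $|A|$.
* For general $G$, Raghavan [10], improving on Sanders and Konyagin [11, 12], covered $A$ by $e^f$ translates of a convex coset progression of rank at most $f$ and size at most $e^f|A|$. Here $f=O(\log K\log\log K)$.
* Following Chang [3] and Schoen [13], Sanders [11] showed that $A$ lies in a single coset progression of rank $K\log^{O(1)}(2K)$ and size at most $\exp(K\log^{O(1)}(2K))|A|$.

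### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $K,L\ge2$, and suppose that
$$|A+a\cdot A|\le K|A|\qquad\text{for all integers }1\le a\le L. \tag{$*$}$$
Put $r=\log K/\log L$ and $M=K^C(2+r)^{Cr}$. Then $A$ is covered by at most $M$ translates of a proper coset progression of rank at most $Cr$ and size at most $M|A|$.

**Corollary 2 (polynomial bounds in every abelian group).**

(a) If $(*)$ holds with $L\ge\log K$, then $A$ is covered by $K^{O(1)}$ translates of a proper coset progression of rank $O(\log K/\log L)$ and size at most $K^{O(1)}|A|$.

(b) If $(*)$ holds with $L=K^{C+1}$, then $A$ is covered by $K^{O(1)}$ cosets of a subgroup of size at most $K^{O(1)}|A|$.

Part (a) is an equivalence up to polynomial losses. Indeed, if $A$ is covered by $M$ translates of a coset progression of rank $k$ and size at most $M|A|$, then $|A+a\cdot A|\le M^3(a+1)^k|A|$.

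**Corollary 3 (Marton's conjecture with optimal dependence on the torsion).** If $mG=0$ with $m\ge2$, and $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{O(\log m)}$ cosets of a subgroup of size at most $|A|$.

**Corollary 4 (Freiman's theorem with optimal rank).** If $|A+A|\le K|A|$ with $K\ge3$, then $A$ is covered by $K^{O(\log\log K)}$ translates of a proper coset progression of rank $O(\log K)$ and size at most $K^{O(\log\log K)}|A|$.

A short additional argument gives the containment form.

**Theorem 5.** If $|A+A|\le K|A|$, then $A$ is contained in a coset progression, not necessarily proper, of rank $O(K)$ and volume at most $e^{O(K)}|A|$.

Section 8 shows that these bounds are sharp up to the implied constants. In particular, the factor $\log\log K$ in Corollary 4 is unavoidable for coset progressions of rank $O(\log K)$. The polynomial Freiman–Ruzsa conjecture over $\mathbb Z$ predicts that this factor disappears when general *convex* progressions are allowed. We do not settle that conjecture.

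### Method and credit

We use the submodularity of the entropy of sums [7, 9]. From [4, 5] we take the fibring identity and the idea of applying an entropic Balog–Szemerédi–Gowers argument [14] to nearly independent partial sums of an array. The pairing of sums with fibres is also familiar from polarization [1]. Section 5 adapts arguments of Raghavan [10], including a refinement credited there to Yip, and of Sanders [12]. We do not assume the main theorems of any of these papers.

There are two main new steps.

* Section 3 gives a decrement that needs no torsion hypothesis. It uses only control of one fixed dilate.
* Section 4 converts control of a large dilate into much better control of that fixed dilate. An almost submodular potential allows the two steps to be iterated at bounded total cost.

We use the following standard facts [15].

* *Plünnecke–Ruzsa:* if $|A+A|\le K|A|$, then $|kA-lA|\le K^{k+l}|A|$.
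* *Ruzsa covering:* if $|S+S'|\le R|S'|$, then $S$ is covered by at most $R$ translates of $S'-S'$.
* *Minkowski's second theorem:* the successive minima of a symmetric convex body $Q\subset\mathbb R^k$ with respect to a lattice $\Lambda$ satisfy $\mu_1\cdots\mu_k\operatorname{vol}(Q)\le2^k\operatorname{covol}(\Lambda)$.

## 2. Entropy calculus

All random variables take finitely many values. A *state* on $G$ is a pair $X=(x\mid w)$ of jointly distributed random variables with $x\in G$. We view it as the law of $x$ given $w$, which is a random probability measure, taken modulo translation. Two states are identified if these random objects have the same distribution. Put $\mathbf H(X)=\mathbf H(x\mid w)$.

For independent realisations $X=(x\mid w)$ and $Y=(y\mid w')$, and a homomorphism $\pi$, define
$$X+Y=(x+y\mid w,w'),\qquad X\wedge Y=(x\mid x-y,w,w'),$$
$$X\times Y=((x,y)\mid w,w'),\qquad \pi X=(\pi x\mid w),\qquad X|\pi=(x\mid\pi x,w).$$
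The operation $\wedge$ is commutative, because $x$ and $y$ differ by a translation once $x-y$ is known. We write $nX$ for the sum of $n$ independent copies of $X$, and $a\cdot X$ for the dilate $(ax\mid w)$. A *refinement* of $X$ is a state $(x\mid w,w'')$.

A state is *symmetric* if $-X=X$. The operations above preserve symmetry. Every state has a symmetrisation $\pm X=(\epsilon x\mid w,\epsilon)$, where $\epsilon$ is an independent uniform sign. For symmetric states,
$$\mathbf H(X+Y)+\mathbf H(X\wedge Y)=\mathbf H(X)+\mathbf H(Y). \tag{1}$$

Define
$$\Delta(X,Y)=\mathbf H(X+Y)-\mathbf H(Y)=\mathbf I(x;x+y\mid w,w')\ge0,$$
$$d(X,Y)=\tfrac12\big(\Delta(X,Y)+\Delta(Y,X)\big),\qquad \sigma(X)=d(X,X)=\mathbf H(2X)-\mathbf H(X).$$
The data processing inequality gives
$$\Delta(X,Y+Z)\le\Delta(X,Y),\qquad \Delta(\pi X,\pi Y)\le\Delta(X,Y). \tag{2}$$
The first of these is the submodularity inequality of [7, 9]. Since $\Delta(X,Z)\le\Delta(X+Y,Z)=\Delta(X,Y+Z)+\Delta(Y,Z)$, it follows that
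$$\Delta(X+Y,Z)\le\Delta(X,Z)+\Delta(Y,Z),\qquad \Delta(X,Z)\le\Delta(X,Y)+\Delta(Y,Z). \tag{3}$$
In particular, $d$ satisfies the triangle inequality.

For possibly dependent $x_1,\dots,x_k$, apply (2) to the sum map $G^k\to G$ and use subadditivity of entropy. This gives
$$\Delta\big((x_1+\dots+x_k\mid w),kZ\big)\le\sum_i\Delta\big((x_i\mid w),Z\big). \tag{4}$$
By (2), the increments $\Delta(X,nX)=\mathbf H((n+1)X)-\mathbf H(nX)$ are non-increasing in $n$. Hence
$$\Delta(X,2nX)\le\frac{\sigma(nX)}n,\qquad \Delta(X,nX)\le\frac{\mathbf H((n+1)X)-\mathbf H(X)}n. \tag{5}$$
If $X'$ refines $X$, then
$$\Delta(X',Z)\le\Delta(X,Z),\qquad d(X',Z)\le d(X,Z)+\tfrac12\big(\mathbf H(X)-\mathbf H(X')\big). \tag{6}$$

The chain rule gives the *fibring identity* of [4]:
$$\Delta(X,Y)=\Delta(\pi X,\pi Y)+\Delta(X|\pi,Y|\pi)+\mathbf I\big(x+y;\pi x\mid\pi(x+y),w,w'\big). \tag{7}$$
Apply it to $X_1\times X_2$ and $Y_1\times Y_2$ with $\pi(x_1,x_2)=x_1-x_2$. For symmetric states we obtain
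$$\Delta(X_1+X_2,Y_1+Y_2)+\Delta(X_1\wedge X_2,Y_1\wedge Y_2)\le\Delta(X_1,Y_1)+\Delta(X_2,Y_2). \tag{8}$$
The same inequality therefore holds with $d$ in place of $\Delta$.

The next lemma says that distance from a fixed state is almost submodular. It is important that the error does not involve the fixed state.

**Lemma 6.** For symmetric states $X,Y_1,Y_2$,
$$d(X,Y_1+Y_2)+d(X,Y_1\wedge Y_2)\le d(X,Y_1)+d(X,Y_2)+\sigma(Y_1)+\sigma(Y_2).$$

*Proof.* By (1), it suffices to prove this with $\Delta(X,\cdot)$ in place of $d(X,\cdot)$. Take independent realisations $x,y_1,y_2,y_1',y_2'$ of $X,Y_1,Y_2,Y_1,Y_2$. Condition every entropy below on all five side variables. Put
$$a=x+y_1,\qquad b=x+y_2,\qquad c=x+y_1'+y_2'.$$
Then
$$\Delta(X,Y_1\wedge Y_2)=\mathbf H(a,b)-\mathbf H(y_1,y_2)=\Delta(X,Y_1)+\Delta(X,Y_2)-\mathbf I(a;b).$$
Also,
$$\mathbf I(a;b)\ge\mathbf I(a;b)-\mathbf I(a;b\mid c)=\mathbf H(c)-\mathbf H(c\mid a)-\mathbf H(c\mid b)+\mathbf H(c\mid a,b).$$
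By symmetry and (2),
$$\mathbf H(c\mid a)\le\mathbf H(c-a)=\mathbf H(2Y_1+Y_2)\le\mathbf H(Y_1+Y_2)+\sigma(Y_1).$$
Likewise $\mathbf H(c\mid b)\le\mathbf H(Y_1+Y_2)+\sigma(Y_2)$. Finally, $\mathbf H(c\mid a,b)\ge\mathbf H(c\mid x,y_1,y_2)=\mathbf H(Y_1+Y_2)$. Hence
$$\mathbf I(a;b)\ge\Delta(X,Y_1+Y_2)-\sigma(Y_1)-\sigma(Y_2),$$
which proves the lemma. ∎

## 3. A decrement valid in every abelian group

Fix the absolute constants
$$J=1260,\qquad b=J^2,\qquad \lambda=2^b,\qquad q=J^3,\qquad t=2^q=\lambda^J,$$
and define
$$F(X)=\sigma(X)+\Delta(\lambda\cdot X,X).$$

**Proposition 7.** There is an absolute constant $C_0$ such that every symmetric state $X$ admits a symmetric state $X'$ with
$$\sigma(X')\le F(X)/14,\qquad d(X,X')\le C_0F(X).$$

*Proof.* Put $D=F(X)$. If $D=0$, take $X'=X$. Assume now that $D>0$.

**Step 1: a state for which (8) is nearly an equality.** For symmetric $Y$, put
$$Y^+=2Y,\qquad Y^-=Y\wedge Y,\qquad \varepsilon(Y)=2\sigma(Y)-\sigma(Y^+)-\sigma(Y^-).$$
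By (8), $\varepsilon(Y)\ge0$. The state $\lambda\cdot Y^-$ refines $(\lambda\cdot Y)^-$, so (6) and (8) give
$$F(Y^+)+F(Y^-)+\varepsilon(Y)\le2F(Y). \tag{9}$$

Let $\eta>0$ be a small absolute constant. Among all states $Y$ obtained from $X$ by some number $n\ge0$ of the operations $Y\mapsto Y^\pm$, choose one minimising $F(Y)+\eta Dn$. Only $n\le1/\eta$ need be considered, so a minimiser exists, and it has $F(Y)\le D$. Each operation at most doubles $\sigma$. By (1), (2) and (6), it also moves the state a distance at most $\frac32\sigma$. Thus $d(X,Y)=O_\eta(D)$.

Put $Y_j=2^jY$ and $f_j=F(Y_j)-F(Y)$. By minimality,
$$f_j\ge-j\eta D,\qquad F(Y_j^-)\ge F(Y)-(j+1)\eta D.$$
So (9) gives $f_{j+1}+\varepsilon(Y_j)\le2f_j+(j+1)\eta D$. Since $f_0=0$, induction shows that $|f_j|$ and $\varepsilon(Y_j)$ are $O_j(\eta D)$. Fix $\eta$ so small that
$$F(Y_j)\le2D,\qquad \varepsilon(Y_j)\le\frac{D}{2^ttJ}\qquad(0\le j\le t+2b). \tag{10}$$

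**Step 2: the face sums of a cube are nearly independent.** Take independent copies $(y_\omega\mid w_\omega)$ of $Y$, indexed by $\omega\in\{0,1\}^t$. Put
$$u_i=\sum_{\omega:\,\omega_i=1}y_\omega,\qquad w=(w_\omega)_\omega,\qquad W=\Big(w,\sum_\omega y_\omega\Big).$$
Entropies of expressions in the $u_i$, given $W$, are unchanged when the indices $i$ are permuted. We claim that
$$\mathbf I(u_t;u_1,\dots,u_{t-1}\mid W)\le\frac D{tJ}. \tag{11}$$

Let $\Pi_j$ be the product of $2^j$ copies of $Y$, and let $\pi$ denote the sum of all coordinates. Define
$$I_j=2^j\sigma(Y)-\sigma(Y_j)-\sigma(\Pi_j|\pi),$$
so that $I_0=0$. Apply (7) to two copies of $\Pi_{j+1}|\pi$, with the homomorphism that sums the first half of the coordinates. The image state is $Y_j^-$, and the fibre state is $(\Pi_j|\pi)\times(\Pi_j|\pi)$. Hence
$$\sigma(\Pi_{j+1}|\pi)\ge\sigma(Y_j^-)+2\sigma(\Pi_j|\pi).$$
This says that $I_{j+1}\le2I_j+\varepsilon(Y_j)$. By (10), $I_{t-1}\le D/(tJ)$.

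Let $\mathbf y$ and $\mathbf y'$ be the arrays on the faces $\omega_t=1$ and $\omega_t=0$. By (7), $I_{t-1}=\mathbf I(\mathbf y+\mathbf y';u_t\mid W)$. The array $\mathbf y+\mathbf y'$ determines $u_1,\dots,u_{t-1}$, so (11) follows.

**Step 3: adding the face sums gains little entropy.** For $0\le k\le q$, put
$$v_k=u_1+\dots+u_{2^k},\qquad h_k=\mathbf H(v_k\mid W).$$
By (1) and (10),
$$h_0=\mathbf H(Y_{t-1}^-)\ge\mathbf H(Y_{t-1})-2D. \tag{12}$$

At the other end, $v_q=\sum_\omega|\omega|y_\omega$, where $|\omega|=\sum_i\omega_i\le\lambda^J$. Write $|\omega|=\sum_{j=0}^{J-1}n_j(\omega)\lambda^j$ with integers $0\le n_j(\omega)\le\lambda$. Then
$$v_q=\sum_{j=0}^{J-1}\lambda^jz_j,\qquad z_j=\sum_\omega n_j(\omega)y_\omega.$$

Let $Z=Y_{t+2b}$, which is the sum of $\lambda$ copies of $Y_{t+b}$. For $0\le n\le\lambda$, inequalities (2), (4), (5) and (10) give
$$\Delta(n\cdot Y,Z)\le\lambda\,\Delta(Y,Y_{t+b})\le\frac{\lambda\,\sigma(Y_{t+b-1})}{2^{t+b-1}}\le\frac{4D}{2^t}.$$
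By (3), the state $Z_j=(z_j\mid w)$ therefore satisfies $\Delta(Z_j,Z)\le4D$. By (2), (3) and (10),
$$\Delta(\lambda^j\cdot Z_j,Z)\le\Delta(Z_j,Z)+j\,\Delta(\lambda\cdot Z,Z)\le(4+2j)D.$$
Summing these bounds with (4), we get
$$h_q\le\mathbf H\big((v_q\mid w)+JZ\big)\le\mathbf H(JZ)+(J^2+3J)D.$$
By (2) and (10),
$$\mathbf H(JZ)\le\mathbf H(Z)+2JD,\qquad \mathbf H(Z)\le\mathbf H(Y_{t-1})+2(2b+1)D.$$
Together with (12), this gives $h_q-h_0\le(5J^2+5J+4)D\le6J^2D$. Since $q=J^3$, there is some $k<q$ with
$$h_{k+1}-h_k\le6D/J. \tag{13}$$

**Step 4: extracting a state with small doubling.** Put $u=v_k$ and $v=v_{k+1}-v_k$. Both have entropy $h_k$ given $W$. By the chain rule and (11),
$$I:=\mathbf I(u;v\mid W)\le\sum_{2^k<i\le2^{k+1}}\mathbf I(u_i;u_1,\dots,u_{i-1}\mid W)\le D/J.$$

Let $v',v''$ be conditionally independent copies of $v$ given $(u,W)$. Each of the pairs $(u+v',u+v'')$ and $(v',v'')$ determines $v'-v''$. Together they determine $(u,v',v'')$. Submodularity of joint entropy gives
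$$\mathbf H(v'-v''\mid W)+\mathbf H(u,v',v''\mid W)\le2h_{k+1}+2h_k.$$
Here $\mathbf H(u,v',v''\mid W)=3h_k-2I$, and $\mathbf H(v\mid u,W)=h_k-I$. So (13) yields
$$\mathbf H(v'-v''\mid u,W)-\mathbf H(v\mid u,W)\le2(h_{k+1}-h_k)+3I\le15D/J.$$

For each value $\xi$ of $(u,W)$, let $V_\xi$ be the law of $v$ given $\xi$, regarded as a state with no side variable. We have shown that $\mathbb E_\xi\Delta(-V_\xi,V_\xi)\le15D/J$. By (3), $\Delta(V_\xi,V_\xi)\le2\Delta(-V_\xi,V_\xi)$. Hence
$$\mathbb E_\xi\,\sigma(\pm V_\xi)\le30D/J.$$

It remains to bound the distance. Put $V=(v\mid u,W)$. Since $Y$ is symmetric,
$$\mathbb E_\xi\,d(\pm V_\xi,Y)=d(V,Y)=\Delta(V,Y)+\tfrac12\big(\mathbf H(Y)-\mathbf H(V)\big).$$
For $n\ge1$, (3) and (4) give $\Delta(n\cdot Y,Y)\le\Delta(n\cdot Y,nY)+\Delta(nY,Y)\le2nD$. The variable $v$ is a combination of the $y_\omega$ with coefficients between $0$ and $t$. So $\Delta(V,Y)=O(D)$ by (3) and (6).

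By (11), $h_k\ge\mathbf H(u_1\mid u_2,\dots,u_t,W)\ge h_0-D$. With (12), this gives $\mathbf H(V)=h_k-I\ge\mathbf H(Y)-4D$. Thus $d(V,Y)=O(D)$.

By Markov's inequality, some $\xi$ satisfies both $\sigma(\pm V_\xi)\le90D/J=D/14$ and $d(\pm V_\xi,Y)=O(D)$. Take $X'=\pm V_\xi$. ∎

## 4. From many dilates to small doubling

Dilation by $\lambda$ need not be injective. We therefore work with an automorphism $g$ such that $g+g^{-1}$ is multiplication by $\lambda$. Such an automorphism always exists on $G\times G$.

**Proposition 8.** Let $g$ be an automorphism of an abelian group with $g+g^{-1}=\lambda$. Let $T\ge1$ be an integer, and let $X$ be a symmetric state with
$$d(X,g^kX)\le D\qquad(0\le k\le T).$$
Then there is a symmetric state $Y$ with $d(X,Y)=O(D)$ and $\sigma(Y)=O(D/T)$.

*Proof.* Define the potential
$$\Psi(Y)=\frac1T\sum_{j=0}^{T-1}d(g^jX,Y).$$
Then $\Psi(X)\le D$ and $d(X,Y)\le\Psi(Y)+D$. For $0\le k\le T$, we have
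$$\Psi(g^kY)\le\Psi(Y)+kD/T,\qquad d(Y,g^kY)\le2\Psi(Y)+kD/T. \tag{14}$$
For the first inequality, note that the two sums differ only in $k$ pairs of terms $d(g^iX,Y)$ and $d(g^{i+T}X,Y)$. The terms in each pair differ by at most $D$. The second inequality then follows from $d(Y,g^kY)\le\Psi(Y)+\Psi(g^kY)$.

**Halving the exponent.** Let $Y$ be symmetric and let $h=g^k$, where $1\le k\le T$. Toss a fair coin, and let $Y^*$ be $Y+hY$ or $Y\wedge hY$ accordingly. The coin is not part of the state, and $\mathbb E$ denotes expectation over the coins. We claim that
$$\mathbb E\,\sigma(Y^*)\le\sigma(Y), \tag{15}$$
$$\mathbb E\,d(Y^*,hY^*)\le\tfrac12\big(d(Y,h^2Y)+\sigma(Y)\big), \tag{16}$$
$$\mathbb E\,\Psi(Y^*)\le\Psi(Y)+\sigma(Y)+kD/T. \tag{17}$$

Inequality (15) is a case of (8). For (16), commutativity shows that $hY^*$ is $h^2Y+hY$ or $h^2Y\wedge hY$. Now apply (8) with
$$(X_1,X_2)=(Y,hY),\qquad (Y_1,Y_2)=(h^2Y,hY).$$
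For (17), apply Lemma 6 with each fixed state $g^jX$, average over $j$, and use (14).

**Round $n$.** Suppose $2\le2^n\le T$. Start from a symmetric state $Y$, and write $s=\sigma(Y)$ and $\psi=\Psi(Y)$. Perform the halving step successively with $k=2^{n-1},2^{n-2},\dots,1$, and call the result $Z$. By (14)–(17),
$$\mathbb E\,\sigma(Z)\le s,\qquad \mathbb E\,\Psi(Z)\le\psi+ns+2^nD/T,$$
$$\mathbb E\,d(Z,gZ)\le s+2^{-n}d(Y,g^{2^n}Y)\le s+2^{1-n}\psi+D/T.$$

Since $\lambda=g+g^{-1}$, inequality (4) gives $\Delta(\lambda\cdot Z,2Z)\le2d(Z,gZ)$. As $\mathbf H(\lambda\cdot Z+Z)\le\mathbf H(\lambda\cdot Z+2Z)$, it follows that $F(Z)\le2\sigma(Z)+2d(Z,gZ)$. Hence
$$\mathbb E\,F(Z)\le f:=4s+2^{2-n}\psi+2D/T.$$
End the round by applying Proposition 7 to each outcome $Z$. The output $Z'$ satisfies
$$\mathbb E\,\sigma(Z')\le f/14,\qquad \mathbb E\,\Psi(Z')\le\psi+ns+2^nD/T+C_0f. \tag{18}$$
These bounds are affine in $s$ and $\psi$, so they may also be averaged over a random input.

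**Iteration.** Start with $Y^{(0)}=X$ and perform rounds $n=1,\dots,\lfloor\log_2T\rfloor$. Let $Y^{(n)}$ be the output of round $n$. Define
$$B_0=D,\qquad B_n=B_{n-1}\Big(1+(2n+14C_0)2^{-n}+\frac{2^n}T\Big).$$
We claim that
$$\mathbb E\,\sigma(Y^{(n)})\le2^{-n}B_n,\qquad \mathbb E\,\Psi(Y^{(n)})\le B_n.$$
This holds for $n=0$. Suppose it holds for $n-1$. Since $D/T\le2^{-n}B_{n-1}$, in round $n$ we have
$$\mathbb Ef\le(8+4+2)\,2^{-n}B_{n-1}.$$
Then (18) gives the claim for $n$.

The series $\sum(2n+14C_0)2^{-n}$ converges, and $\sum_{2^n\le T}2^n/T\le2$. So $B_n=O(D)$ throughout. After the last round, Markov's inequality gives an outcome with $\sigma=O(D/T)$ and $\Psi=O(D)$. ∎

## 5. From small doubling to a progression

We first pass to a state whose iterated sums grow slowly.

**Lemma 9.** Let $Y$ be symmetric with $\sigma(Y)\le s$, where $s>0$, and let $n\ge1$ be an integer. Then $Y$ has a symmetric refinement $Z$ with
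$$\mathbf H(Y)-\mathbf H(Z)\le ns,\qquad \mathbf H(2^nZ)-\mathbf H(Z)\le6ns.$$

*Proof.* On symmetric refinements of $Y$, consider the non-negative functional
$$\Phi(Z)=\sigma(Z)+\big(\mathbf H(Y)-\mathbf H(Z)\big)/n.$$
Choose $Z$ with $\Phi(Z)\le s$ and with $\Phi(Z)$ within $2^{-n}s$ of the infimum. This gives the first bound, and also $\sigma(Z)\le s$.

For each $m\ge1$, the state $Z\wedge mZ$ is another symmetric refinement of $Y$. By (8), near-minimality and (1),
$$\sigma((m+1)Z)-\sigma(mZ)\le\sigma(Z)-\sigma(Z\wedge mZ)\le\frac{\mathbf H((m+1)Z)-\mathbf H(mZ)}n+2^{-n}s.$$
Summing over $2^j\le m<2^{j+1}$ gives
$$\sigma(2^{j+1}Z)\le(1+1/n)\,\sigma(2^jZ)+2^{j-n}s.$$
Hence $\sigma(2^jZ)\le2es\le6s$ for $j\le n$. Summing over $j<n$ proves the second bound. ∎

Let $U$ be the uniform distribution on $A$, regarded as a state.

**Proposition 10.** Let $E\ge1$, and let $N\ge(800E)^6$ be an integer. Suppose $|A+A|\le e^E|A|$, and suppose that a state $Z=(z\mid w)$ satisfies
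$$\Delta(U,Z)\le E,\qquad \Delta(Z,U)\le E,\qquad \mathbf H(NZ)-\mathbf H(Z)\le E.$$
Then $A$ is covered by $e^{O(E)}$ translates of a proper coset progression of rank at most $48E/\log N$ and size at most $e^{O(E)}|A|$.

*Proof.* Give the compact dual group $\widehat G$ its Haar probability measure. Put
$$\varphi(\gamma)=\mathbb E_w\big|\mathbb E[\gamma(z)\mid w]\big|^2,\qquad \Gamma=\{\gamma:\varphi(\gamma)\ge1-3E/N\}.$$
Taking arguments in $(-\pi,\pi]$, define
$$\|x\|=\sup_{\gamma\in\Gamma}\frac{|\arg\gamma(x)|}{2\pi},\qquad B(\tau)=\{x\in G:\|x\|\le\tau\},\qquad \rho=N^{-1/3}.$$

**Step 1: $B(1/10)$ is small.** By (2),
$$\mathbf H(U+NZ)\le\mathbf H(U+Z)+\mathbf H(NZ)-\mathbf H(Z)\le\log|A|+2E.$$
Every probability distribution $p$ satisfies $\sum p(x)^2\ge e^{-\mathbf H(p)}$. Apply this to the conditional laws of $U+NZ$, and use Jensen's inequality and Parseval's identity. We obtain
$$\int|\widehat U|^2\varphi^N\ge e^{-2E}/|A|.$$
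Outside $\Gamma$ we have $\varphi^N\le e^{-3E}$, and $\int|\widehat U|^2=1/|A|$. So
$$\int_\Gamma|\widehat U|^2\ge e^{-2E}/(2|A|).$$

Let $\mu$ be uniform on a finite non-empty set $S\subset B(1/10)$. Then $|\widehat\mu|\ge1/2$ on $\Gamma$, so
$$1/|S|\ge\int|\widehat U|^2|\widehat\mu|^2\ge e^{-2E}/(8|A|).$$
Therefore
$$|B(1/10)|\le8e^{2E}|A|. \tag{19}$$

**Step 2: a translate of $B(\rho/2)$ contains much of $A$.** Let $m=\lceil16E\rceil$. Let $(y\mid w')$ realise $mZ$, independently of $(z,w)$. Write $Q_x$ for the law of $(x+y,w')$, and $\overline Q_w$ for the law of $(z+y,w')$ given $w$. By (5),
$$\mathbb E\,D_{\rm KL}(Q_z\,\|\,\overline Q_w)=\Delta(Z,mZ)\le E/m\le1/16.$$
Call $(z,w)$ *good* if this divergence is at most $1/8$. This event has probability at least $1/2$. If $(x,w)$ and $(x',w)$ are both good, Pinsker's inequality shows that $Q_x$ and $Q_{x'}$ are within total variation distance $1/2$.

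Fix such $x,x'$ and a character $\gamma\in\Gamma$. Put $c(w')=\mathbb E[\gamma(y)\mid w']$. Then
$$\mathbb E|\gamma(y)-c(w')|^2=1-\varphi(\gamma)^m\le51E^2/N.$$
So the event
$$\mathcal E_x=\{(p,w'):|\gamma(p-x)-c(w')|\le22E/\sqrt N\}$$
has $Q_x$-probability at least $8/9$. Also $Q_x(\mathcal E_{x'})\ge8/9-1/2$. The two events therefore intersect, which gives $|\gamma(x)-\gamma(x')|\le44E/\sqrt N$. Since $\gamma\in\Gamma$ was arbitrary,
$$\|x-x'\|\le11E/\sqrt N\le\rho/2.$$

Let $A'$ be a largest intersection of $A$ with a translate of $B(\rho/2)$. Let $u$ be uniform on $A$ and independent of $(z,w)$. Given $u+z$, $w$ and the event that $(z,w)$ is good, there are at most $|A'|$ possibilities for $u$. Hence
$$\log|A|-E\le\mathbf H(u\mid u+z,w)\le\log2+\tfrac12\log|A'|+\tfrac12\log|A|.$$
Thus $|A'|\ge e^{-2E}|A|/4$. By Ruzsa covering, $A$ is covered by $4e^{3E}$ translates of $A'-A'\subset B(\rho)$. With (19), we also have
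$$|B(1/10)|\le e^{8E}|B(\rho)|. \tag{20}$$

**Step 3: the rank.** Let $\Lambda_0$ be the group of bounded real vectors $(v_\gamma)_{\gamma\in\Gamma}$ for which some $x\in G$ satisfies $\gamma(x)=e^{2\pi iv_\gamma}$ for all $\gamma\in\Gamma$. Let $\Lambda_0(\tau)$ be its closed ball of radius $\tau$ in the supremum norm. By (19), the subgroup $H=B(0)$ is finite. For $\tau<1/2$, the $H$-cosets in $B(\tau)$ correspond bijectively to the points of $\Lambda_0(\tau)$. In particular, $\Lambda_0$ is discrete.

Put $\Omega=\Lambda_0(\rho)$, and let $k$ be the dimension of its real span. If $k=0$, then $B(\rho)=H$ and we are done. Otherwise choose a basis $v_1,\dots,v_k\in\Omega$ whose determinant has maximal absolute value. By Cramer's rule,
$$\Omega\subset Q:=\sum_i[-1,1]v_i.$$

Let $k'=\min(k,\lfloor16E\rfloor)$. The sets
$$\Omega+3\sum_{i\le k'}n_iv_i\qquad(n_i\in\mathbb Z,\ 0\le n_i\le\rho^{-1/2})$$
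are disjoint. They lie in $\Lambda_0(1/10)$, because $\rho+48E\sqrt\rho\le1/10$. So (20) gives $\rho^{-k'/2}\le e^{8E}$, that is, $k'\le48E/\log N\le2E$. This forces $k=k'$.

**Step 4: the progression.** The lattice $\Lambda=\Lambda_0\cap\operatorname{span}\Omega$ contains $\Lambda'=\bigoplus\mathbb Zv_i$. Each coset of $\Lambda'$ has at most $3^k$ points in $Q$. Hence $|\Omega|\le3^k[\Lambda:\Lambda']$.

Let $\mu_i$ be the successive minima of $Q$ with respect to $\Lambda$, attained by independent vectors $b_i\in\Lambda\cap\mu_iQ$. Minkowski's second theorem gives $\prod\mu_i^{-1}\ge[\Lambda:\Lambda']$. The points $\sum n_ib_i$ with integers $0\le n_i\le1/\mu_i$ are distinct, and their norms are at most $k^2\rho\le1/20$.

Choose $x_i\in G$ corresponding to $b_i$. Then
$$P=H+\Big\{\sum n_ix_i:0\le n_i\le1/\mu_i\Big\}$$
is a proper coset progression contained in $B(1/20)$, and $|P|\ge3^{-k}|B(\rho)|$. By (19), $|P|\le8e^{2E}|A|$. By (20), $|B(\rho)+P|\le e^{O(E)}|P|$.

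Ruzsa covering now covers $B(\rho)$ by $e^{O(E)}$ translates of $P-P$. The set $P-P$ is covered by $2^k$ translates of $P$. Together with Step 2, this completes the proof. ∎

## 6. Proof of Theorem 1 and its corollaries

**Proof of Theorem 1.** For $1\le a\le L$, the hypothesis gives $\Delta(a\cdot U,U)\le\log K$. Also $\Delta(-U,U)\le2\log K$, since $|A-A|\le K^2|A|$. By (3), $\Delta(-a\cdot U,U)\le3\log K$. So the symmetric state $X=\pm U$ satisfies
$$\Delta(a\cdot X,X)\le3\log K\qquad(|a|\le L). \tag{21}$$

We claim that some symmetric state $Y$ on $G$ satisfies
$$d(X,Y)=O(\log K),\qquad \sigma(Y)=O(r). \tag{22}$$
If $L<\lambda+1$, take $Y=X$. Otherwise put
$$T=\Big\lfloor\frac{\log L}{\log(\lambda+1)}\Big\rfloor,\qquad g=\begin{pmatrix}\lambda&-1\\1&0\end{pmatrix}.$$
The matrix $g$ acts as an automorphism of $G\times G$, and $g+g^{-1}=\lambda$. For $0\le k\le T$, the entries of $g^k$ have absolute value at most $(\lambda+1)^k\le L$. Subadditivity of entropy over the two coordinates, together with (3) and (21), gives
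$$d\big(X\times X,g^k(X\times X)\big)=\Delta\big(g^k(X\times X),X\times X\big)\le12\log K.$$
Apply Proposition 8 and project to the first coordinate. By (2), projection increases neither $d$ nor $\sigma$. This proves (22).

Let $n=\lceil C_1\log(L(2+r))\rceil$, where $C_1\ge1$ will be chosen shortly. Note that $nr\ge\log K$. Apply Lemma 9 to $Y$. By (6), the resulting symmetric state $Z$ satisfies
$$d(U,Z)=d(X,Z)=O(nr),\qquad \mathbf H(2^nZ)-\mathbf H(Z)=O(nr),$$
with constants independent of $C_1$.

Since $\Delta\le2d$, the doubling and entropy hypotheses of Proposition 10 hold with $N=2^n$ and $E=C_2nr\ge1$. Here $C_2$ is absolute and independent of $C_1$. If $C_1$ is large enough, then $2^n\ge(800C_2nr)^6$. Proposition 10 now gives rank $O(E/n)=O(r)$. Its covering and size factors are
$$e^{O(E)}=(L(2+r))^{O(r)}=K^{O(1)}(2+r)^{O(r)}.\qquad∎$$

**Proof of Corollary 2.** If $L\ge\max(2,\log K)$, then $2+r\le L^3$. Hence $(2+r)^r\le K^3$, which proves (a). In (b), the rank is at most $C/(C+1)<1$, so the progression is a coset of a subgroup. ∎

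**Proof of Corollary 3.** We need a bound on sums of dilates due to Bukh [2], and include a short proof. Put $B=A-A$. By Plünnecke–Ruzsa and Ruzsa covering, $B+B$ is covered by $K^5$ translates of $B$.

Suppose $a\cdot B$ is covered by $R$ translates of $B$. Since $2\cdot B\subset B+B$, the set $(2a)\cdot B$ is covered by $RK^5$ translates. Hence $(2a+1)\cdot B\subset(2a)\cdot B+B$ is covered by $RK^{10}$ translates. By induction,
$$|A+a\cdot A|\le|B+a\cdot B|\le K^{4+10\log_2a}|A|.$$

Dilation by $a$ depends only on $a$ modulo $m$. So $(*)$ holds for every $L$, with $K$ replaced by $(2K)^{O(\log m)}$. By Corollary 2(b), $A$ is covered by $M=(2K)^{O(\log m)}$ cosets of a subgroup $H$ with $|H|\le M|A|$.

If $|H|>|A|$, pass repeatedly to subgroups of prime index until the size is at most $|A|$. Each index is at most $m$, so the total index is at most $mM$. The number of cosets needed is then at most $mM^2=(2K)^{O(\log m)}$. ∎

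**Proof of Corollary 4.** We have $|A+2\cdot A|\le|3A|\le K^3|A|$. Apply Theorem 1 with $L=2$ and with $K^3$ in place of $K$. ∎

## 7. Proof of Theorem 5

We may assume that $K\ge3$. We first show that
$$\Delta(U,nU)\le\log(1+2K/n)\qquad(n\ge1). \tag{23}$$

Let $x_1,\dots,x_{2k}$ be independent and uniform on $A$, and put $z_i=x_{2i-1}+x_{2i}$. Let $x=x_{2\iota}$, where $\iota$ is independent and uniform on $\{1,\dots,k\}$. By exchangeability and data processing,
$$\Delta(U,(2k-1)U)=\mathbf I\Big(x;\sum_iz_i\Big)\le\mathbf I(x;z_1,\dots,z_k).$$

Let $R(z)$ be the number of pairs in $A^2$ with sum $z$. Given $z_1,\dots,z_k$, the density of $x$ relative to $U$ is
$$\bar f(a)=\frac1k\sum_if(a,z_i),\qquad f(a,z)=\frac{|A|\,1_A(z-a)}{R(z)}.$$
For each $a\in A$, the variables $f(a,z_i)$ are independent with mean $1$. If $a$ is uniform on $A$ and independent of the $z_i$, then $\mathbb Ef(a,z_i)^2=|A+A|/|A|\le K$. By Jensen's inequality,
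$$\mathbf I(x;z_1,\dots,z_k)=\mathbb E[\bar f\log\bar f]\le\log\mathbb E\bar f^2\le\log(1+K/k).$$
This proves (23), since $\Delta(U,nU)$ is non-increasing. Using $\log(1+y)\le\sqrt y$ and summing, we obtain
$$\mathbf H(NU)-\mathbf H(U)\le3\sqrt{KN}.$$

Let $P$ be the progression from Corollary 4, of rank $k_0=O(\log K)$, and let $U_P$ be uniform on $P$. Then $|P|\le e^{O(K)}|A|$ and $|A+P|\le e^{O(K)}|P|$. By (2), a suitable integer $N=O(K)$ satisfies
$$\mathbf H(U_P+NU)-\mathbf H(U_P)\le\Delta(U,U_P)+3\sqrt{KN}\le\tfrac N2\log2.$$

We finish with an entropic variant of Chang's covering argument [3]. Take independent uniform elements $a_i,a_i'\in A$ and independent fair bits $\epsilon_i\in\{0,1\}$. Each variable $a_i+\epsilon_i(a_i'-a_i)$ is uniform on $A$. Condition on all the $a_i,a_i'$, and add the terms $\epsilon_i(a_i'-a_i)$ to $U_P$ one at a time. The total expected entropy increase is at most $\frac N2\log2$. So for some $n<N$ and some choice of the first $n$ pairs, the expected next increase is at most $\frac12\log2$.

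For this choice, put
$$Q=P+\sum_{i\le n}\{0,a_i'-a_i\}.$$
The next increase is always non-negative, and it equals $\log2$ whenever $a_{n+1}'-a_{n+1}\notin Q-Q$. Hence at least half of the pairs in $A^2$ have their difference in $Q-Q$. Some translate of $Q-Q$ therefore contains at least half of $A$.

By Ruzsa covering, $A\subset S+2Q-2Q$ for some set $S$ with $|S|\le2K$. Adjoin the elements of $S$ as generators with coefficients in $\{0,1\}$. The resulting coset progression contains $A$ and has rank at most $k_0+N+2K=O(K)$. Its volume is at most
$$4^{k_0}|P|\,5^N\,2^{2K}\le e^{O(K)}|A|.\qquad∎$$

## 8. Sharpness

**The exponent in Corollary 3.** Let $m\ge256$, $\ell=\lfloor\sqrt m\rfloor$ and $A=\{0,\dots,\ell-1\}^n\subset(\mathbb Z/m\mathbb Z)^n$. We may take $K=2^n$.

Let $H$ be a subgroup with $|H|\le|A|$. Let $h_i$ be the number of values taken by the $i$th coordinate on those elements of $H$ whose earlier coordinates vanish. Then $\prod h_i=|H|$, and each coset of $H$ meets $A$ in at most $\prod\lceil\ell h_i/m\rceil$ points. The $i$th factor is $1$ if $h_i\le\sqrt m$. Otherwise it is at most $2\sqrt{h_i}\le h_i^{3/4}$. So at least $|A|^{1/4}=K^{(\log_2\ell)/4}$ cosets are needed.

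**The rank in Theorem 1 and Corollary 4.** The box $\{1,\dots,N\}^n\subset\mathbb Z^n$ satisfies $(*)$ with $K=(L+1)^n$. A progression of rank less than $n$ lies in a hyperplane, so at least $N$ translates of it are needed. Letting $N\to\infty$ shows that rank $n\gg r$ is necessary.

**The factor $(2+r)^{Cr}$.** Lovett and Regev [8, Theorem 1.4] proved the following. For each $c\ge1$ there is $\delta>0$ such that, for all large $n$, some intersection $A$ of a lattice with a symmetric convex body in $\mathbb R^n$ satisfies
$$|A\cap P|\le n^{-\delta n}|A|$$
for every generalised arithmetic progression $P$ of rank at most $cn$ and size at most $|A|$.

By volume packing, this set satisfies $(*)$ with $K=(4L+5)^n$, so that $r\asymp n$. A proper progression of size at most $M|A|$ is covered by $O(M^2)$ translates of a subprogression of size at most $|A|$, as one sees by repeatedly halving a side. Thus any version of Theorem 1 with rank $O(r)$ needs $M\ge r^{\Omega(r)}$ for large $r$. For $L=2$, this is $K^{\Omega(\log\log K)}$.

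**Theorem 5.** A set of $n$ affinely independent points of $\mathbb Z^n$ has $K=(n+1)/2$. Every progression containing it has rank at least $n-1$ and size at least $2^{n-1}$.
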